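\documentclass[11pt,leqno]{amsart}
\usepackage[letterpaper,textwidth=6.1in,textheight=8.8in,centering]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\g}{\mathfrak g}
\newcommand{\gh}{\mathfrak h}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\pl}{pl}
\title[Inverse differential monodromy]{Inverse Differential Monodromy and Completeness for $(G,q)$-Wronskians}
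\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Zeitlin showed that the central connection of a generic Feigin--Frenkel--Hernandez oper of type ADE is a $(G,q)$-Wronskian whose $q$-connection has Steinberg form. We invert this construction. For every ADE type, every $0<k<1$, and every nonresonant residue at zero, the central connection gives a bijection from affine opers with apparent singularities onto entire $(G,q)$-Wronskians of explicitly prescribed growth, taken modulo the Cartan torus. Under a further nonresonance condition, the affine oper is determined by its $(G,q)$-oper, and even by its Bethe roots. In rank one and for nonresonant momentum, it follows that every solution of the quantum Wronskian relation with the analytic properties postulated by Bazhanov, Lukyanov, and Zamolodchikov comes from exactly one monster potential. The oper is reconstructed by a $\db$-problem in the spectral parameter.
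\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{From shifted monodromy to an inverse problem}
The ODE/IM correspondence produces solutions of the functional relations of quantum KdV models from linear differential equations. Its first instance concerned anharmonic oscillators \cite{DT}. Bazhanov, Lukyanov, and Zamolodchikov obtained further solutions by adding apparent singularities, and asked whether this description is complete \cite{BLZ}. In higher rank the oscillators are replaced by Feigin--Frenkel--Hernandez (FFH) opers \cite{FF,FH}, whose connection coefficients solve the $QQ$-system \cite{MRV,MR1,MR2}. Zeitlin assembled these coefficients into one group-valued function and identified it with a $(G,q)$-Wronskian \cite{Z}. We determine which Wronskians arise from differential equations, and show that the equation can be recovered.

Let $G$ be a simply connected simple complex group of type ADE, with Coxeter number $h$, opposite Borel subgroups $B_\pm=HN_\pm$, and fundamental representations $V_i$, $i\in I$. We use the conventions of \cite[Section~2]{Z}. Thus $f=\sum_if_i$ is principal nilpotent, $v_\theta$ is a normalized highest-root vector, and $v_{\omega_i}\in V_i$ is a highest-weight vector. The Dynkin diagram has a bipartition $I=I_0\sqcup I_1$, with colors $\epsilon_i\in\{0,1\}$ and Coxeter element $c=c_1c_0$. A fixed $a\in G$ takes $\Lambda=f+v_\theta$ to $D=\Ad(a^{-1})\Lambda\in\gh$, where
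\[
 \nu_i:=\omega_i(D)=e^{\pi\ii\epsilon_i/h}p_i
\]
and $(p_i)$ is the Perron eigenvector of the adjacency matrix.

We fix $0<k<1$ and $\ell\in\gh$, and put
\[
 q=e^{-2\pi\ii k},\qquad Z=e^{2\pi\ii\ell},\qquad
 \varrho=\frac1{h(1-k)},\qquad \lambda=z^ku,\qquad \mu=z+\lambda .
\]
Throughout, $\ell$ is \emph{generic} in the sense of \cite[Definition~3.24]{Z}. This means that no root vanishes on $\ell$, and that no difference of two weights of a fundamental representation takes on $\ell$ a nonzero value in $\ZZ_{\ge0}+k\ZZ_{\ge0}$.

\begin{definition}\label{def:op}
The set $\Op_\ell$ consists of the operators
\[
 \mathcal L=z\partial_z+f+b(z)+(z+z^ku)v_\theta
\]
such that $b$ is a rational $\mathfrak b_+$-valued function, regular at $0$ and $\infty$, with $b(0)=\ell$, and such that for every $u$ all solutions are meromorphic at the poles of $b$. Two operators are identified if they are conjugate by a rational $N_+$-valued function of $z$ that is regular at $\infty$ and equals $1$ at $0$.
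\end{definition}

The generic FFH opers of \cite{Z} are the members with $b=\ell+\sum_j\frac{z}{z-w_j}(-\theta^\vee+X(j))$. Definition~\ref{def:op} does not prescribe the local form of the apparent singularities, and so allows them to collide. The \emph{vacuum} is the member with $b=\ell$. Its data carry a superscript $\circ$.

Each $\mathcal L$ has a Frobenius frame $Y_{\mathrm F}$ at zero and a sectorial frame $Y_{\mathrm{as}}=Y_{\mathrm F}C(u)$ at infinity. The latter is normalized by the phase $\mathcal P(z;u)$, the sum of the nondecaying terms in the termwise primitive of $\mu^{1/h}dz/z$ at $z=\infty$. The coefficient of $\log z$ in $\mathcal P$ is $\lambda_{\log}(u)=\binom{1/h}{\varrho}u^\varrho$ if $\varrho\in\ZZ$, and zero otherwise. The main theorem of \cite{Z} gives
\begin{equation}\label{eq:St}
 \mathscr M(u):=C(qu)^{-1}ZC(u)\in U_c\,s(u),\qquad
 s(u)=\exp\bigl(2\pi\ii\gamma\lambda_{\log}(u)D\bigr)\dot c,
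\end{equation}
where $\gamma=e^{2\pi\ii/h}$ and $U_c=N_+\cap\dot cN_-\dot c^{-1}$. This condition makes $\mathscr M$ a $Z$-twisted Miura $(G,q)$-oper, and the minors of $C$ satisfy the full $QQ$-system. For even $h$ it is equivalent to the universality of the $(G,q)$-Wronskian $C$ \cite[Corollary~5.14 and Theorem~6.19]{Z}. We call any holomorphic map $C:\CC\to G$ satisfying \eqref{eq:St} an \emph{entire Wronskian}.

\subsection{Admissible Wronskians and the main theorem}
The growth of $C$ is governed by one scalar function. For $z$ and $u$ on the logarithmic cover with $|\arg\lambda-\arg z|\le\pi$, we set
\[
 S(z;u)=\int_0^z\mu^{1/h}\frac{dz}{z},\qquad
 \kappa(u)=\lim_{|z|\to\infty}\bigl(S(z;u)-\mathcal P(z;u)\bigr).
\]
The integral is radial, and $\arg\mu$ lies between $\arg\lambda$ and $\arg z$. The substitution $y=z^{1-k}/u$ gives
\begin{equation}\label{eq:kappa}
 \kappa(u)=\kappa_0u^\varrho-\frac{\lambda_{\log}(u)\log u}{1-k}
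\end{equation}
with a constant $\kappa_0$. If $\varrho\notin\ZZ$, then $\kappa_0=\Gamma(k\varrho)\Gamma(-\varrho)/\bigl((1-k)\Gamma(-1/h)\bigr)$. In all cases $\kappa(e^{2\pi\ii}u)-\kappa(u)$ is a nonzero multiple of $u^\varrho$. We write $Q_i(u)$ for the highest-weight coefficient of $C(u)v_{\omega_i}$. Its zeros are the \emph{Bethe roots}.

\begin{definition}\label{def:adm}
An entire Wronskian is \emph{admissible} if, for every $i\in I$,
\[
 \log Q_i(u)=\nu_i\kappa(u)-\frac{\omega_i(\ell)}k\log u+O(1),\qquad
 u^{\ell/k}C(u)v_{\omega_i}=O\bigl(e^{\nu_i\kappa(u)}\bigr)
\]
as $u\to\infty$ in each closed subsector of $|\arg u+\epsilon_i(1-k)\pi|<\pi$. We denote the set of admissible Wronskians by $\Wr_\ell$.
\end{definition}

The definition makes no reference to a differential equation, and imposes nothing along the omitted ray, where the Bethe roots accumulate. The torus $H$ acts on $\Wr_\ell$ by left multiplication without changing $\mathscr M$.

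\begin{theorem}\label{thm:main}
Let $G$ be of type ADE, let $0<k<1$, and let $\ell$ be generic. The central connection of every $\mathcal L\in\Op_\ell$ is admissible. Conversely, for every admissible $C$ there are a unique $\mathcal L\in\Op_\ell$ and a unique $\tau\in H$ such that $\tau C$ is the central connection of $\mathcal L$. Thus the central connection gives a bijection
\[
 \Op_\ell\xrightarrow{\ \sim\ }H\backslash\Wr_\ell .
\]
\end{theorem}

The theorem includes odd Coxeter numbers, roots of unity $q$, and logarithmic phases. A stronger nonresonance condition allows us to discard the Frobenius frame.

\begin{corollary}\label{cor:roots}
Suppose also that $\alpha(\ell)\notin\ZZ+k\ZZ$ for every root $\alpha$. Then $\mathcal L\mapsto\mathscr M$ is a bijection from $\Op_\ell$ onto the set of matrices \eqref{eq:St} with $C$ admissible. Moreover, $\mathcal L$ is determined by the zero divisors of the functions $Q_i$.
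\end{corollary}

\subsection{Monster potentials}
For $G=SL_2$ we write $k=1/(1+\alpha)$ and $\ell=\operatorname{diag}(k\beta/2,-k\beta/2)$, so that $\varrho=(1+\alpha)/2\alpha$. As in \cite{MRu}, a \emph{monster potential} is a function
\[
 V(x)=x^{2\alpha}+\frac{\beta^2-1/4}{x^2}-2\frac{d^2}{dx^2}\log p(x^{2\alpha+2}),
\]
where $p$ is a polynomial, here with $p(0)\neq0$, such that $-\partial_x^2+V-E$ has trivial monodromy at the nonzero poles for every $E$. The hypotheses below are conditions (i)--(iii) of \cite[Section~2]{BLZ}.

\begin{corollary}\label{cor:BLZ}
Let $\alpha>0$, $\varrho\notin\ZZ$, and $\pm\beta\notin\ZZ_{\ge0}+(1+\alpha)\ZZ_{\ge0}$. Put $q_0=e^{\pi\ii/(1+\alpha)}$. Let $A_\pm$ be entire functions with $A_\pm(0)=1$ and
\begin{gather*}
 q_0^{\beta}A_+(q_0s)A_-(q_0^{-1}s)-q_0^{-\beta}A_+(q_0^{-1}s)A_-(q_0s)=q_0^\beta-q_0^{-\beta},\\
 \log A_\pm(s)=\frac{\pi}{\cos(\pi/2\alpha)}(-s)^\varrho\mp\frac\beta2\log(-s)+O(1),
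\end{gather*}
the latter in closed subsectors of $|\arg(-s)|<\pi$. Then $A_\pm$ are the normalized spectral determinants of exactly one monster potential, with $E$ a fixed positive multiple of $s$.
\end{corollary}

\subsection{Relation to previous work}
The map in Theorem~\ref{thm:main}, the Steinberg form \eqref{eq:St}, and the Lie-theoretic normalizations are due to Zeitlin \cite{Z}, building on \cite{MRV,MR1,MR2,CGM,FKSZ}. That paper treats the direct problem only. The uniqueness of the oper attached to a quantum state is part of \cite[Conjecture~0.1]{MR1}, and completeness in general type is discussed as an open problem in \cite[Section~1.2]{MR2}.

The closest earlier results on completeness are in rank one. Conti and Masoero treat solutions with real Bethe roots for $\alpha>1$ and large momentum, conditionally on a conjecture about monster potentials \cite{CM}. Masoero and Ruzza treat $\alpha=1$ by Darboux transformations \cite{MRu}. Their result also covers resonant momenta, which ours does not. Fioravanti and Rossi derive linear problems from rank-one functional relations through a Marchenko-type equation \cite{FR}. The idea of applying inverse scattering to this question appears in their work. We know of no earlier completeness theorem in higher rank.

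Our reconstruction follows the general pattern of inverse scattering for first-order systems \cite{BC} and of $\db$-dressing \cite{ZM}. The leading growth of the $Q$-functions is familiar from WKB calculations \cite{BLZ,DDMST}. Lemma~\ref{lem:WKB} is a version of the reduction in \cite{MRV} that is uniform in $u$, and Lemma~\ref{lem:per} is a variant of the Ramis--Sibuya argument \cite{Sib}. The main new ingredient is Proposition~\ref{prop:key}. It shows that matching three consecutive Stokes flags controls the dressing problem on a closed half-plane of $z$, including the turning points.

We do not count the elements of $\Op_\ell$, and we do not decide when all their poles have the standard FFH form. Nor do we prove that the eigenvalues of the quantum $Q$-operators are admissible.

\subsection{Organization of the paper}
Section~\ref{sec:frames} collects the properties of frames and Stokes flags. Section~\ref{sec:direct} proves admissibility and injectivity, and sharpens the asymptotics of an arbitrary admissible Wronskian. Section~\ref{sec:vac} contains the uniform estimate for the vacuum. Section~\ref{sec:rec} reconstructs the oper, and Section~\ref{sec:cor} proves the corollaries.

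\section{Frames and Stokes flags}\label{sec:frames}
In this section we recall the input from \cite{Z} and attach a sequence of flags to every entire Wronskian.

All norms are Hermitian and invariant under a maximal compact subgroup for which the weight spaces are orthogonal. Constants in $O$, $\lesssim$, and $\asymp$ are independent of $z$ and $u$ when their arguments stay in bounded intervals. The letter $\eps$ denotes a positive exponent, which may be decreased and may depend on a chosen closed subsector. We write $t=\log z$.

\subsection{Lie-theoretic data}
We have $\dot c^{-1}=\dot c_0\dot c_1$, where $\dot c_\epsilon=\prod_{i\in I_\epsilon}\widehat s_i$ and $\widehat s_iv_{\omega_i}=-f_iv_{\omega_i}$. The Pl\"ucker morphism $\pl_i:\bigwedge^2V_i\to\bigotimes_{i'\sim i}V_{i'}$ sends $v_{\omega_i}\wedge\widehat s_iv_{\omega_i}$ to $\bigotimes_{i'\sim i}v_{\omega_{i'}}$, and is injective on the submodule generated by this wedge. A flag $\mathcal F=gB_+$ is determined by its lines $\CC gv_{\omega_i}$. It also determines the planes
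\[
 \Pi_i(\mathcal F)=g\operatorname{span}(v_{\omega_i},f_iv_{\omega_i}).
\]
The stabilizer of all the lines $\CC v_{\omega_i}$ and $\CC f_iv_{\omega_i}$ is $HN'$, where $N'=[N_+,N_+]$.

For $j\pi/h<\vartheta<(j+1)\pi/h$, the element $H_\vartheta=\operatorname{Re}(e^{\ii\vartheta}D)$ lies in the open Weyl chamber of an element $\mathsf w_j$. Here $\mathsf w_{-1}=1$ and $\mathsf w_j=\mathsf w_{j-1}c_\epsilon$ with $\epsilon\equiv j+1\pmod 2$. At $\vartheta=j\pi/h$, the positive roots vanishing on $\mathsf w_j^{-1}H_\vartheta$ are the simple roots of this color $\epsilon$. These facts are in the proofs of \cite[Theorem~3.13 and Proposition~6.20]{Z}.

A \emph{label} is a pair $(i,m)\in I\times\ZZ$ with $m\equiv\epsilon_i\pmod2$. We put
\[
 \omega_{i,m}=\mathsf w_m\omega_i,\qquad \nu_{i,m}=\omega_{i,m}(D)=p_ie^{-\pi\ii m/h}.
\]
Then $\nu_{i,m}+\nu_{i,m+2}=\sum_{i'\sim i}\nu_{i',m+1}$. For $|\vartheta-m\pi/h|\le\pi/h$, the weight $\omega_{i,m}$ takes the largest value on $H_\vartheta$ among the weights of $V_i$. It is the only such weight when the inequality is strict. A label is \emph{inner} for $j$ if $m\in\{j,j+1\}$, and \emph{outer} if $m\in\{j-1,j+2\}$. In these two cases $\omega_{i,m}$ equals $\mathsf w_j\omega_i$ and $\mathsf w_js_i\omega_i$, respectively.

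\subsection{Normalized frames}
Here we check that the results of \cite{Z} apply to all of $\Op_\ell$. We write $\Omega=(|z|+|\lambda|)/|\mu|$.

\begin{lemma}\label{lem:WKB}
Suppose that $z$ stays away from the poles of $b$ and that $\Omega\lesssim|\mu|^{1/h}$. There is a function $X=O(\Omega)$ such that the substitution $Y=\mu^{\rho^\vee/h}\exp(\mu^{-1/h}X)\,a\,Y_1$ transforms $\mathcal L$ into
\[
 \partial_t+\mu^{1/h}D+R,\qquad R=O\bigl(\Omega^2|\mu|^{-1/h}\bigr).
\]
\end{lemma}
\begin{proof}
The first factor gives $\partial_t+\mu^{1/h}\Lambda+x+O(|\mu|^{-1/h})$, where $x=b_\gh+(\partial_t\mu/h\mu)\rho^\vee\in\gh$. We have $x=O(\Omega)$ and $\partial_tx=O(\Omega^2)$. The rotation $\mathsf Q=\Ad e^{2\pi\ii\rho^\vee/h}$ has fixed space $\gh$. It preserves the decomposition $\g=\ker\ad\Lambda\oplus[\g,\Lambda]$ and acts on the first summand as a Coxeter element \cite[Theorem~2.6]{Z}. Hence $\gh\subset[\g,\Lambda]$, and we may choose $X$ linear in $x$ with $[X,\Lambda]=x$. The second factor removes $x$, and all the terms it creates are $O(\Omega^2|\mu|^{-1/h})$.
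\end{proof}

\begin{proposition}\label{prop:frames}
Let $\mathcal L\in\Op_\ell$.
\begin{enumerate}[label=(\alph*)]
\item There is a unique solution $Y_{\mathrm F}=P(z,\lambda)z^{-\ell}$ with $P$ holomorphic and $G$-valued on $(\CC\setminus\{\text{poles}\})\times\CC$ and $P(0,0)\in N_-$. The function $P(0,\lambda)$ is independent of $\mathcal L$.
\item For every closed interval $J$ of length less than $h\pi$, there is a $G$-valued solution $Y_J$, entire in $u$, with
\[
 Y_J=z^{\rho^\vee/h}a\,(1+o(1))\,e^{-\mathcal PD}\qquad(z\to\infty,\ \arg z\in J),
\]
locally uniformly in $u$. The frame $Y_{\mathrm{as}}$ has this form on a sector of opening greater than $2\pi$ that meets $-\pi<\arg z<0$.
\item The matrix $C=Y_{\mathrm F}^{-1}Y_{\mathrm{as}}$ is an entire Wronskian and depends only on the class of $\mathcal L$.
\end{enumerate}
\end{proposition}
\begin{proof}
The verification in \cite[Section~3.4]{Z} uses three properties of the operator. First, the coefficient of $z^m\lambda^n$ in $P$ is determined by a linear equation whose inverse is $O(1/(m+n))$, by genericity. The series therefore converges, and it is $G$-valued by \cite[Proposition~3.2]{Z}.

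Second, for bounded $u$, Lemma~\ref{lem:WKB} gives the operator $\partial_t+(\partial_t\mathcal P)D+O(|z|^{-\eps})$ in a gauge $z^{\rho^\vee/h}a(1+O(|z|^{-\eps}))$. This is the conclusion of \cite[Proposition~3.27]{Z}. The theorem of \cite{CGM}, in the form of \cite[Proposition~3.29]{Z}, then gives a normalized frame on $h\vartheta_1<\arg z<h(\vartheta_2+\pi)$ whenever $[\vartheta_1,\vartheta_2]$ contains no Stokes direction. It is $G$-valued by the proof of \cite[Lemma~3.5]{Z}. Every $J$ lies in such a sector.

Third, the solutions are single-valued at the poles of $b$, so the frames extend by continuation at fixed $u$. Thus the five hypotheses of \cite{Z} hold, with the same phase as for the vacuum, and \cite[Theorem~3.13]{Z} gives \eqref{eq:St}. The gauge transformations of Definition~\ref{def:op} preserve both normalizations.
\end{proof}

\subsection{The flags of an entire Wronskian}
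For an entire Wronskian $C$ and $m=-\epsilon_i-2n$, we define
\[
 \Psi_{i,m}(u)=e^{2\pi\ii n\gamma^n\nu_i\lambda_{\log}(u)}\,Z^{-n}C(q^nu)v_{\omega_i}.
\]
If $C$ comes from an oper, then $Y_{\mathrm F}\Psi_{i,m}$ is the rescaled rotated solution of \cite[Proposition~3.42]{Z}. A solution is determined by its leading term on a ray where it is subdominant. Comparing frames on overlapping intervals therefore gives
\begin{equation}\label{eq:col}
 Y_{\mathrm F}\Psi_{i,m}=Y_J\,\dot c^{-n}v_{\omega_i}
 \qquad\text{whenever $J$ meets }\bigl((m-1)\pi,(m+1)\pi\bigr).
\end{equation}
The vector $\dot c^{-n}v_{\omega_i}$ has weight $\omega_{i,m}$.

\begin{lemma}\label{lem:Cj}
For every entire Wronskian there are entire maps $C_j:\CC\to G$, $j\in\ZZ$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item Up to nowhere vanishing entire factors independent of $C$, the vector $\Psi_{i,m}$ equals $C_jv_{\omega_i}$ for inner labels and $C_jf_iv_{\omega_i}$ for outer labels.
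\item $\pl_i(\Psi_{i,m+2}\wedge\Psi_{i,m})=\bigotimes_{i'\sim i}\Psi_{i',m+1}$.
\item The element $\tau_0=C_j(0)C_j^\circ(0)^{-1}$ lies in $H$ and is independent of $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:St}, $Z^{-1}C(qu)v_{\omega_i}=C(u)s(u)^{-1}v_{\omega_i}$. This gives (a) for $C_{-2}=C\dot c_0$. The root factorization of $U_c$ gives
\[
 \mathscr M=n_1\,(s\dot c^{-1})\,\dot c_1^{-1}n_0\dot c_0^{-1},
\]
where $n_\epsilon$ is entire with values in $\prod_{i\in I_\epsilon}U_{\alpha_i}$. For $i\in I_1$, the vector $ZC(u/q)v_{\omega_i}=C(u)\mathscr M(u/q)v_{\omega_i}$ is therefore a fixed multiple of $C(u)n_1(u/q)f_iv_{\omega_i}$. For $i\in I_0$, the element $n_1$ fixes $f_iv_{\omega_i}$. Hence (a) holds for $C_{-1}(u)=C(u)n_1(u/q)$. We define the remaining maps by $C_{j-2}(u)=Z^{-1}C_j(qu)$.

By (a) with $j=m$, the two sides of (b) differ by a scalar independent of $C$. For the vacuum it equals one \cite[Proposition~3.42]{Z}.

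The section $U_c\dot c$ meets each conjugacy class at most once \cite{St}, so $\mathscr M(0)=\mathscr M^\circ(0)$. Thus $C(0)C^\circ(0)^{-1}$ centralizes $Z$. By genericity $Z$ is regular, and its centralizer is $H$. The formulas for $C_j$ now give (c).
\end{proof}

We call $\mathcal F_j(u)=C_j(u)B_+$ the \emph{Stokes flags}. The lines of $\mathcal F_j$ have the inner labels. The inner and outer labels together give the lines of $\mathcal F_{j-1},\mathcal F_j,\mathcal F_{j+1}$.

\section{Spectral asymptotics and the direct problem}\label{sec:direct}
In this section we prove that the map of Theorem~\ref{thm:main} is well defined and injective. We also show that an admissible Wronskian is asymptotic to the vacuum in every direction.

We use $\widetilde Z=e^{2\pi\ii\ell/k}$, which is regular by genericity, and
\[
 \psi_{i,m}(u)=e^{-\nu_{i,m}\kappa(u)}u^{\ell/k}\Psi_{i,m}(u),\qquad
 \Sigma_m=\{|\arg u-m(1-k)\pi|<\pi\}.
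\]
The definitions, \eqref{eq:kappa}, and Lemma~\ref{lem:Cj}(b) give
\begin{align}
 \psi_{i,m}(e^{2\pi\ii(1-k)}u)&=\widetilde Z\psi_{i,m-2}(u),\label{eq:rot}\\
 \psi_{i,m}(e^{2\pi\ii}u)&=e^{\nu_{i,m}(\kappa(u)-\kappa(e^{2\pi\ii}u))}\widetilde Z\psi_{i,m}(u),\label{eq:turn}\\
 \pl_i(\psi_{i,m+2}\wedge\psi_{i,m})&=\textstyle\bigotimes_{i'\sim i}\psi_{i',m+1}.\label{eq:pl}
\end{align}
The intersection $\Sigma_m\cap\Sigma_{m+2}$ is nonempty and lies in $\Sigma_{m+1}$. We say that $C$ \emph{has limits} if, for every label,
\[
 \psi_{i,m}(u)=\xi_{i,m}+O(|u|^{-\eps})
\]
on closed subsectors of $\Sigma_m$, with constant vectors $\xi_{i,m}\ne0$.

\subsection{Admissibility of the central connection}

\begin{proposition}\label{prop:direct}
The central connection of every $\mathcal L\in\Op_\ell$ has limits, and they are the limits $\xi_{i,m}^\circ$ of the vacuum.
\end{proposition}
\begin{proof}
Fix a closed subsector of $\Sigma_m$. Choose a ray without poles whose argument is so close to $m\pi$ that $|\arg\lambda-m\pi|$ and $|\arg\lambda-\arg z|$ stay below a constant less than $\pi$. On this ray $\Omega\lesssim1$, and Lemma~\ref{lem:WKB} applies for $|\lambda|\ge1$ with $R=O(|\lambda|^{-1/h})$. With $\nu=\nu_{i,m}$ and $v=\dot c^{-n}v_{\omega_i}$ as in \eqref{eq:col}, consider
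\[
 y(t)=v+\int_t^\infty e^{(S(t')-S(t))(D-\nu)}R(t')y(t')\,dt'.
\]
The exponential has norm at most one, because $|\arg\mu-m\pi|<\pi$. The equation therefore has a solution $y=v+O(|\lambda|^{-1/h})$, and $e^{-\nu S}y$ is a subdominant solution of the reduced equation. Comparison with \eqref{eq:col} gives
\[
 \psi_{i,m}(u)=\lambda^{\ell/k}P(z,\lambda)^{-1}\mu^{\rho^\vee/h}\exp(\mu^{-1/h}X)\,a\,e^{-\nu S}y .
\]
We evaluate this at $|\lambda|=1$.

Now repeat the construction with $z$ set to zero at fixed $\lambda$, that is, for $k\lambda\partial_\lambda+f+\ell+\lambda v_\theta$. The right side becomes a nonzero vector independent of $\mathcal L$ and of $|u|$. On the range $1\le|\lambda|\le|u|^{1/2}$ we have $|z|\le|u|^{-1/2k}$, and the two versions of $\mu,S,X,R$ differ by $O(|u|^{-1/2k})$. This range has length $O(\log|u|)$ in $t$. The rest of the ray contributes $O(|u|^{-1/2h})$ to each integral. By Gronwall's inequality, the two right sides differ by $O(|u|^{-\eps})$. The limit is independent of $\arg u$ by Lindel\"of's theorem, since $\psi_{i,m}$ is bounded and holomorphic.
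\end{proof}

\begin{lemma}\label{lem:limits}
If an entire Wronskian has limits, then it is admissible, and there is a unique $\tau\in H$ with $\tau\xi_{i,m}=\xi_{i,m}^\circ$ for all labels.
\end{lemma}
\begin{proof}
We pass to the limit in Lemma~\ref{lem:Cj}(a), \eqref{eq:rot}, and \eqref{eq:pl}. The inner limits for $j$ span the lines of a flag $\mathcal F_j^\infty$, and the outer limits lie in the planes $\Pi_i(\mathcal F_j^\infty)$. The limits satisfy \eqref{eq:pl} and $\xi_{i,m}=\widetilde Z\xi_{i,m-2}$.

Choose $g\in G$ with $gv_{\omega_i}=\xi_{i,-\epsilon_i}$ for all $i$. For $i\in I_0$, these relations give $\xi_{i,-2}\in g(\widehat s_iv_{\omega_i}+\CC v_{\omega_i})$. Hence, for some $n\in\prod_{I_0}U_{\alpha_i}$, the highest-weight columns of $gn\dot c_0$ are the limits with $m\in\{-2,-1\}$. Repeating the step, we find $n'\in\prod_{I_1}U_{\alpha_i}$ such that the highest-weight columns of $gn\dot c_0n'\dot c_1$ are the limits with $m\in\{-3,-2\}$. They are also those of $\widetilde Z^{-1}g$. Since $\dot c_0n'\dot c_0^{-1}\in N_+$, we obtain
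\[
 g^{-1}\widetilde Zg\in N_+\dot cN_+ .
\]

We apply two results of \cite{Z} over $\CC$ with the trivial shift. By \cite[Lemma~4.14]{Z}, the last inclusion implies $g\in B_-N_+$. The highest-weight coefficients of the limits are thus nonzero, which gives admissibility. By \cite[Theorem~5.21]{Z}, we can multiply $g$ on the right by an element of $N_+$ so that $g^{-1}\widetilde Zg\in U_c\dot c$. This element is then determined by its conjugacy class, so $\tau=g^\circ g^{-1}$ centralizes $\widetilde Z$ and lies in $H$. An element of $H$ fixing all the limits belongs to $gN_+g^{-1}$ and is trivial.
\end{proof}

\subsection{Injectivity}

\begin{proposition}\label{prop:inj}
If the central connections of $\mathcal L,\mathcal L'\in\Op_\ell$ lie in the same $H$-orbit, then $\mathcal L=\mathcal L'$ in $\Op_\ell$.
\end{proposition}
\begin{proof}
The preceding two results give $C=C'$. Hence
\[
 g(z,\lambda):=P'P^{-1}=Y_{\mathrm{as}}'Y_{\mathrm{as}}^{-1}.
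\]
In a faithful representation, write $g=\sum_ng_n(z)\lambda^n$. The asymptotics on $|u|=1$ give $g_n=O(|z|^{A-kn})$ at infinity, with $A$ independent of $n$. At a pole of $b$ or $b'$, the Laurent coefficients of $g$ at fixed $u$ are entire in $u$. Some bound on the pole order holds for uncountably many $u$, and hence for all $u$. The $g_n$ are therefore rational with a common denominator, and they vanish for large $n$.

Put $\lambda=\zeta^h$ and $\widehat g=\Ad(\zeta^{-\rho^\vee}g\zeta^{\rho^\vee})$. This is a Laurent polynomial in $\zeta$ of determinant one, so its degree $e$ is nonnegative. In this gauge both operators have coefficient $\zeta\Lambda+O(1)$. The leading coefficient of $\widehat g$ thus commutes with $\ad\Lambda$. For generic $z$, its image $W\ne0$ is stable under $\ad\Lambda$. It is stable under $\mathsf Q$ as well, because $\widehat g(\gamma\zeta)=\mathsf Q^{-1}\widehat g(\zeta)\mathsf Q$.

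Suppose $e>0$. Then all homogeneous invariant polynomials of positive degree vanish on $W$, so $W$ consists of nilpotent elements. It contains an eigenvector $x$ of $\ad\Lambda$. The eigenvalue is nonzero, since $\ker\ad\Lambda$ is a Cartan subalgebra. The vectors $\mathsf Q^nx$, $0\le n<h$, have distinct eigenvalues. Their sum is therefore a nonzero element of $W\cap\gh$, which is impossible. Thus $e=0$.

It follows that $\Ad(\zeta^{-\rho^\vee})(g^{-1}\lambda\partial_\lambda g)$ is bounded as $\zeta\to\infty$. Every nonzero element of $\lambda\g[\lambda]$ has positive degree in this grading, so $g$ is independent of $\lambda$. Boundedness of $\widehat g$ now gives $g\in B_+$. Comparing the coefficients of $f$ shows that its Cartan factor is central, and $g(0)=1$ gives $g\in N_+$. Finally, $z^{-\rho^\vee/h}gz^{\rho^\vee/h}\to1$ gives $\log g=o(|z|)$, so $g$ is regular at infinity.
\end{proof}

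\subsection{From bounds to limits}
Here we show that the functional equation improves the bounded errors of Definition~\ref{def:adm} to convergence at a power rate.

\begin{lemma}\label{lem:per}
Let $\Sigma$ be an open sector of opening greater than $\vartheta>0$, and let $\zeta$ be a root of unity. Let $F$ be holomorphic and bounded near infinity on closed subsectors of $\Sigma$. If $F(e^{\ii\vartheta}u)=\zeta F(u)+O(|u|^{-\eps})$ on closed subsectors of $\Sigma\cap e^{-\ii\vartheta}\Sigma$, then $F=F_\infty+O(|u|^{-\eps})$ on closed subsectors of $\Sigma$, for a constant $F_\infty$. If $\zeta\neq1$, then $F_\infty=0$.
\end{lemma}
\begin{proof}
Replacing $F$ by a power, we may assume $\zeta=1$. In the variable $x=u^{-2\pi/\vartheta}$, a sufficiently wide closed subsector covers a punctured disc, and the branches of $F$ differ by $O(|x|^\eps)$. A partition of unity in $\arg x$ joins them into a bounded function whose $\db$-derivative is $O(|x|^{\eps-1})$. This derivative lies in $L^p$ for some $p>2$, so the function is H\"older continuous at $x=0$. The last assertion follows by taking the limit in the original relation.
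\end{proof}

\begin{proposition}\label{prop:boot}
Every admissible Wronskian has limits.
\end{proposition}
\begin{proof}
By \eqref{eq:rot}, each $\psi_{i,m}$ and the logarithm of its highest-weight coefficient are bounded on closed subsectors of $\Sigma_m$. Equations \eqref{eq:rot}--\eqref{eq:pl} give
\[
 \pl_i\bigl(\psi_{i,m}(e^{2\pi\ii k}u)\wedge\psi_{i,m}(u)\bigr)
 =e^{Au^\varrho}\textstyle\bigotimes_{i'\sim i}\psi_{i',m+1}(u)
\]
with a constant $A\neq0$. The wedge lies in the submodule on which $\pl_i$ is injective, and it is bounded on closed subsectors of $\Sigma'=\Sigma_m\cap e^{-2\pi\ii k}\Sigma_m$. The sector $\Sigma'\cap\Sigma_{m+1}$ is nonempty, and on each of its rays the tensor product is bounded below. Hence $\operatorname{Re}(Au^\varrho)\le0$ on this open sector, and the inequality is strict because $A\neq0$. The wedge thus decays exponentially along a ray. By the two-constants theorem it is $O(|u|^{-\eps})$ on closed subsectors of $\Sigma'$. Lemma~\ref{lem:per}, with $\vartheta=2\pi k$, shows that $\psi_{i,m}$ divided by its highest-weight coefficient converges at a power rate.

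Let $F_i(u)$, for $|\arg u|<\pi$, be the logarithm of the highest-weight coefficient of $\psi_{i,m}(e^{\pi\ii m(1-k)}u)$. By \eqref{eq:rot}, it depends on $m$ only through an additive constant. With $\mathsf TF(u)=F(e^{\pi\ii(1-k)}u)$, equation \eqref{eq:pl} and the previous paragraph give
\[
 (\mathsf T+\mathsf T^{-1})F_i-\sum_{i'\sim i}F_{i'}=\mathrm{const}+O(|u|^{-\eps})
 \qquad(|\arg u|<k\pi).
\]
The Cartan matrix is invertible, so we can remove the constants by translating the $F_i$. The adjacency matrix is diagonalizable with eigenvalues $\zeta+\zeta^{-1}$, where $\zeta\neq1$ is a $2h$-th root of unity. The corresponding component of $(F_i)$ satisfies $(\mathsf T-\zeta)(\mathsf T-\zeta^{-1})F=O(|u|^{-\eps})$. Two applications of Lemma~\ref{lem:per} give $F=O(|u|^{-\eps})$.
\end{proof}

\subsection{Asymptotics along the Bethe rays}
From now on $C$ is admissible. After multiplying it by an element of $H$, we assume $\xi_{i,m}=\xi^\circ_{i,m}$. The two edges of $\Sigma_m$ project to a single ray $L_m\subset\CC$.

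\begin{lemma}\label{lem:ray}
For large $|u|$ in the region $|\arg u-m(1-k)\pi|\le\pi+|u|^{-\varrho}$,
\[
 |\psi_{i,m}|\asymp1,\qquad \psi_{i,m}-\psi_{i,m}^\circ=O(|u|^{-\eps}).
\]
\end{lemma}
\begin{proof}
Only the edges need attention. Let $u$ lie in a narrow sector about the upper edge, and put $u'=e^{-2\pi\ii}u$ and $E=e^{\nu_{i,m}(\kappa(u')-\kappa(u))}$. We omit the index $i$. The point $u$ lies in $\Sigma_{m+1}\cap\Sigma_{m+2}$, and $u'$ lies in $\Sigma_{m-1}\cap\Sigma_{m-2}$. Up to errors $O(|u|^{-\eps})$, we therefore have
\[
 \psi_{m+2}(u)=\xi_{m+2},\qquad \widetilde Z\psi_{m-2}(u')=\xi_m .
\]
By \eqref{eq:turn}, $\widetilde Z\psi_m(u')=E^{-1}\psi_m(u)$. Equation \eqref{eq:pl} at $u$ and at $u'$ shows that
\[
 \pl\bigl(\psi_{m+2}(u)\wedge\psi_m(u)\bigr)\quad\text{and}\quad
 E^{-1}\pl\bigl(\psi_m(u)\wedge\widetilde Z\psi_{m-2}(u')\bigr)
\]
both equal $\pl(\xi_{m+2}\wedge\xi_m)\ne0$, up to $O(|u|^{-\eps})$. Moreover, $\psi_m(u)$ lies in $\Pi_i(u^{\ell/k}\mathcal F_{m+1}(u))$. This plane is within $O(|u|^{-\eps})$ of $\Pi_i(\mathcal F_{m+1}^\infty)=\operatorname{span}(\xi_m,\xi_{m+2})$. The two wedge relations determine the two coordinates of $\psi_m(u)$, and give
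\begin{equation}\label{eq:two}
 \psi_m(u)=\xi_m+E\,\xi_{m+2}+O\bigl(|u|^{-\eps}(1+|E|)\bigr).
\end{equation}

On rays just below the edge, $\psi_m(u)\to\xi_m$, so $E\to0$. On rays just above it, $E^{-1}\psi_m(u)=\widetilde Z\psi_m(u')\to\xi_{m+2}$, so $E\to\infty$. Since $\log E$ is a constant multiple of $u^\varrho$, we have $|E|=1$ on the edge. Hence $E$ is bounded when $u$ is in the stated region, and $E^{-1}$ is bounded when $u'$ is. The lemma follows by comparing \eqref{eq:two} with the same formula for the vacuum.
\end{proof}

\section{A uniform estimate for the vacuum}\label{sec:vac}
In this section we bound the transport of Lie algebra elements that stabilize consecutive Stokes flags. We write $Y^\circ$ for the Frobenius frame of the vacuum. For a weight $d>0$, we put $|y|_d=|d^{-\rho^\vee/h}y|$ in every representation, including the adjoint one. Unless another weight is specified, we use
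\[
 d=d(z,u)=1+|\mu|+|\operatorname{Im}z|+|z|^{h/(h+1)} .
\]

Throughout the section $|u|$ is large. The zeros of $\mu$ in the $t$-plane lie on the line $|z|=r_0:=|u|^{1/(1-k)}$, with spacing greater than $2\pi$. For the strip $j\pi\le\operatorname{Im}t\le(j+1)\pi$, let $t_*$ be a zero nearest to its middle line. On the strip we have
\begin{equation}\label{eq:mu}
 |\mu|\asymp(|z|+|\lambda|)\min(1,|t-t_*|).
\end{equation}
We also put $\delta=r_0^{-1/(h+1)}$.

\subsection{Transport along the real axis}

\begin{lemma}\label{lem:gron}
Suppose $\arg z\in\{j\pi,(j+1)\pi\}$ and $j\pi\le\arg\lambda\le(j+1)\pi$. Let $(i,m)$ be inner for $j$. Every $V_i$-valued solution $y$ of the vacuum equation satisfies
\[
 |y(z)|_d\lesssim\bigl|e^{\nu_{i,m}(S(z')-S(z))}\bigr|\,|y(z')|_d
\]
for $z,z'$ on this ray with $|u|^{-1/k}\le|z|\le|z'|$.
\end{lemma}
\begin{proof}
The part of the ray where $|t-t_*|\le\delta$ is an interval of length at most $2\delta$, on which $d\asymp\delta^{-h}$. After conjugation by the constant $\delta^{\rho^\vee}$, the coefficient of the equation there is $O(\delta^{-1})$. The transport and the increment of $S$ across this interval are therefore bounded.

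On the rest of the ray, \eqref{eq:mu} gives $d\asymp|\mu|$ and $\Omega\lesssim|\mu|^{1/h}$. Lemma~\ref{lem:WKB} applies, and
\[
 \int|R|\,|dt|\lesssim r_0^{-1/h}\int_\delta^1x^{-2-1/h}dx+\int_{|\lambda|\ge1}|\lambda|^{-1/h}|dt|\lesssim1 .
\]
Since $j\pi\le\arg\mu\le(j+1)\pi$, the eigenvalue of $\mu^{1/h}D$ with the largest real part is $\mu^{1/h}\nu_{i,m}$. Gronwall's inequality completes the proof.
\end{proof}

The next lemma converts maximal contraction of a flag into a bound on its stabilizer.

\begin{lemma}\label{lem:sing}
Let $T\in G$, and let $\mathcal F$ be a flag with lines $\CC x_i$ and Borel subalgebra $\mathfrak b$. If $\|T^{-1}\|_{V_i}|Tx_i|\le K|x_i|$ for every $i$, then $|\Ad(T)X|\le K^{2|I|}|X|$ for all $X\in\mathfrak b$.
\end{lemma}
\begin{proof}
Let $s_1\ge s_2\ge\cdots$ be the singular values of $\Ad T^{-1}$, and let $N=\dim\mathfrak b$. The positive roots sum to $2\sum_i\omega_i$. The Cartan decomposition therefore gives $s_N=1$ and $s_1\cdots s_N=\prod_i\|T^{-1}\|_{V_i}^2$. By the Iwasawa decomposition, the singular values of the restriction $\Ad T^{-1}:\Ad(T)\mathfrak b\to\mathfrak b$ have product
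\[
 \prod_i\bigl(|x_i|/|Tx_i|\bigr)^2\ge K^{-2|I|}s_1\cdots s_N .
\]
They are at most $s_1,\dots,s_N$, respectively. The smallest one is thus at least $K^{-2|I|}$.
\end{proof}

\subsection{Three flags and a half-plane}

\begin{proposition}\label{prop:key}
For large $|u|$ and $|\lambda|\ge1$, the estimate
\[
 |\Ad(Y^\circ(z;u))X|_d\lesssim|\Ad(u^{\ell/k})X|
\]
holds in each of the following cases.
\begin{enumerate}[label=(\alph*)]
\item $\arg z=n\pi$, and $X\in\g$ stabilizes $\mathcal F^\circ_{n-1}(u)$ and $\mathcal F^\circ_n(u)$.
\item $j\pi\le\arg z\le(j+1)\pi$, and $X$ stabilizes $\mathcal F^\circ_{j-1}(u)$, $\mathcal F^\circ_j(u)$, and $\mathcal F^\circ_{j+1}(u)$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{The boundary rays.}
In case (a), choose the branch of $\arg u$ and $j\in\{n-1,n\}$ so that $j\pi\le\arg\lambda\le(j+1)\pi$. Then $u$ lies in the closures of $\Sigma_j$ and $\Sigma_{j+1}$. Put $T=d^{-\rho^\vee/h}Y^\circ u^{-\ell/k}$. At $|\lambda|=1$, the phase $S$ is bounded, and $Y^\circ u^{-\ell/k}=P^\circ(z,\lambda)\lambda^{-\ell/k}$ is bounded with bounded inverse. For an inner label, Lemma~\ref{lem:gron} between this point and $z$ gives
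\[
 \|T^{-1}\|_{V_i}\lesssim|e^{\nu_{i,m}S(z)}|.
\]
The same lemma between $z$ and infinity, together with \eqref{eq:col}, gives
\[
 |T\psi_{i,m}^\circ|\lesssim|e^{-\nu_{i,m}S(z)}|.
\]
By Lemma~\ref{lem:ray}, $|\psi^\circ_{i,m}|\asymp1$. Lemma~\ref{lem:sing}, applied to the flag $u^{\ell/k}\mathcal F_j^\circ$, proves (a).

\emph{The interior.}
We construct a nowhere vanishing holomorphic function $M$ on the half-strip $|\lambda|\ge1$ with $|M|\asymp d$. Let $x(t)$ be the distance from $t$ to the nearer boundary line of the strip. By \eqref{eq:mu},
\[
 d\asymp(|z|+|\lambda|)\min\bigl(1,\,|t-t_*|+x(t)+\delta\bigr).
\]
Choose $t_1$ and $t_2$ with the same real part as $t_*$, outside the strip and beyond the boundary line nearest to $t_*$. Their distances from that line are taken to be $x(t_*)+\delta$ and $x(t_*)+\delta+1$. On the strip, $|t-t_1|\asymp|t-t_*|+x(t)+\delta$ and $|t-t_2|\asymp1+|t-t_1|$. We may therefore take
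\[
 M=\lambda\Bigl(1+|u|^{-1}\bigl(e^{-\pi\ii(j+1/2)}z\bigr)^{1-k}\Bigr)\frac{t-t_1}{t-t_2}.
\]

In case (b), the function $\Ad(M^{-\rho^\vee/h}Y^\circ)X$ is holomorphic on the half-strip. It satisfies the required bound on the two rays by (a), and on the end $|\lambda|=1$ directly. For fixed $u$ it is $\exp O(|z|^{1/h})$, by Proposition~\ref{prop:frames}(b). The opening is $\pi$ and $1/h<1$, so the Phragm\'en--Lindel\"of principle gives (b).
\end{proof}

\section{Reconstruction of the differential operator}\label{sec:rec}
In this section we construct an oper with central connection $C$. We first compare the Stokes flags of $C$ with those of the vacuum by smooth maps. We then correct the failure of holomorphy by a $\db$-problem. The symbol $\db$ always refers to the variable $u$.

\subsection{Comparison maps}
We use the density
\[
 \sigma(u)=|u|^{-\eps}\sum_m\bigl(\operatorname{dist}(u,L_m)+|u|^{1-\varrho}\bigr)^{-1}.
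\]
The sum runs over the finitely many $m$ relevant to the strips under consideration. Note that $\sigma\gtrsim|u|^{-1-\eps}$.

\begin{lemma}\label{lem:Theta}
For each $j$ there is a smooth $G$-valued function $\Theta_j$, defined for large $|u|$, that carries $\mathcal F^\circ_{j-1},\mathcal F^\circ_j,\mathcal F^\circ_{j+1}$ to $\mathcal F_{j-1},\mathcal F_j,\mathcal F_{j+1}$. The conjugate $\widehat\Theta_j=u^{\ell/k}\Theta_ju^{-\ell/k}$ satisfies
\[
 \widehat\Theta_j=1+O(|u|^{-\eps}),\qquad |\db\widehat\Theta_j|\lesssim\sigma .
\]
Moreover, $\Theta_{j-2}(u)=Z^{-1}\Theta_j(qu)Z$.
\end{lemma}
\begin{proof}
It suffices to treat two consecutive values of $j$, and to define the other maps by the last formula.

\emph{Local holomorphic choices.}
Fix a branch of $u^{\ell/k}$ on a sector. The lines of $u^{\ell/k}\Psi^\circ_{i,m}$, for the inner and outer labels, give a point $\mathbf x(u)$ in a product of projective spaces. For $g\in G$, let $O_g$ be the set of tuples whose lines all have nonzero highest-weight coefficient after applying $g^{-1}$. These open sets cover the product, because each $V_i$ is irreducible.

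When $\mathbf x(u)$ lies in a compact subset of $O_g$ and $|u|$ is large, Lemma~\ref{lem:ray} gives Gauss factorizations
\[
 g^{-1}u^{\ell/k}C_j=n_-\tau n_+,\qquad g^{-1}u^{\ell/k}C_j^\circ=n_-^\circ\tau^\circ n_+^\circ .
\]
The inner labels show that $n_-^\circ$ is bounded, and that $n_-(n_-^\circ)^{-1}$ and $\tau(\tau^\circ)^{-1}$ are $1+O(|u|^{-\eps})$. Write $n_+f_iv_{\omega_i}=f_iv_{\omega_i}+y_iv_{\omega_i}$. Up to a common factor, the highest-weight coefficients of the outer vectors are $\omega_i(\tau)y_i$ and $\omega_i(\tau^\circ)y_i^\circ$. Hence $y_i/y_i^\circ=1+O(|u|^{-\eps})$. Let $\tau'\in H$ be the element near $1$ with $\alpha_i(\tau')=y_i/y_i^\circ$. Then
\[
 \widehat\Theta_g=g\,n_-\,\tau\tau'(\tau^\circ)^{-1}(n_-^\circ)^{-1}g^{-1}=1+O(|u|^{-\eps})
\]
is holomorphic, and it matches the inner and outer lines.

\emph{Gluing.}
Choose a smooth partition of unity subordinate to finitely many $O_g$. Pull it back by $\mathbf x$ on each of two sectors covering the plane, and multiply by a partition of unity in $\arg u$. We obtain a finite partition $(\chi_l)$, with holomorphic choices $\widehat\Theta_l$ near the supports. Lemma~\ref{lem:ray} and Cauchy's estimate give $|\nabla\chi_l|\lesssim|u|^\eps\sigma$.

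Define $\widehat\Theta_j$ as the barycenter, that is, the solution near $1$ of $\sum_l\chi_l\log(\widehat\Theta^{-1}\widehat\Theta_l)=0$. It is the limit of the iteration
\[
 \widehat\Theta\longmapsto\widehat\Theta\exp\sum_l\chi_l\log(\widehat\Theta^{-1}\widehat\Theta_l),
\]
started at one of the $\widehat\Theta_l$. Each step preserves the matching of lines. The barycenter commutes with conjugation, so $\Theta_j$ is independent of the branch. It is smooth in the weights, holomorphic in the points, and equal to $1$ when all the points are $1$. Its derivatives in the weights are therefore $O(|u|^{-\eps})$, which gives the bound on $\db\widehat\Theta_j$.
\end{proof}

Both families of flags are holomorphic in $u$. Hence $\Theta_j^{-1}\db\Theta_j$ stabilizes the three vacuum flags, and Proposition~\ref{prop:key}(b) gives
\begin{equation}\label{eq:beta}
 \bigl|\Ad(Y^\circ)(\Theta_j^{-1}\db\Theta_j)\bigr|_d\lesssim\sigma(u)
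 \qquad\bigl(j\pi\le\arg z\le(j+1)\pi,\ |\lambda|\ge1\bigr).
\end{equation}

\subsection{The weighted \texorpdfstring{$\db$}{dbar}-problem}
For fixed $z$, the weight has the form $d(u)=A_1|u-u_0|+A_2$ with $A_1,A_2>0$. The constants in the next lemma do not depend on $A_1,A_2,u_0$.

\begin{lemma}\label{lem:dbar}
Let $\varsigma\ge0$ be locally bounded. Suppose that $U(u)=\int\varsigma(u')|u-u'|^{-1}dA(u')$ tends to zero at infinity and that $\eta=\sup U$ is sufficiently small. For every measurable $\beta:\CC\to\g$ with $|\beta|_d\le\varsigma$, the equation $g^{-1}\db g=\beta$ has a continuous solution $g=e^X$ with $|X|_d\lesssim\eta$ and $|X|_d\to0$ at infinity. For fixed $d$ and $\varsigma$, pointwise continuous or holomorphic dependence of $\beta$ on a parameter passes to $X$.
\end{lemma}
\begin{proof}
The weight of a component of principal degree $l$ is $d^{\,e}$, where $e=l/h\in(-1,1)$. On this component we invert $\db$ by the kernel
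\[
 K=\frac1{\pi(u-u')}\quad(e\le0),\qquad
 K=\frac{u_0-u}{\pi(u-u')(u_0-u')}\quad(e>0).
\]
For $e\le0$, the inequality $d(u)/d(u')\le1+|u-u'|/|u_0-u'|$ and H\"older's inequality give
\[
 \int|K|\Bigl(\frac{d(u')}{d(u)}\Bigr)^e\varsigma\,dA\le U(u)+U(u)^{1+e}U(u_0)^{-e}.
\]
For $e>0$, we distinguish the cases $|u'-u_0|\ge|u-u_0|$ and $|u'-u_0|\le|u-u_0|$, and find
\[
 |K|\Bigl(\frac{d(u')}{d(u)}\Bigr)^e\le\frac1{|u-u'|}+\frac{\min\bigl(1,d(u')/d(u)\bigr)^e}{|u_0-u'|}.
\]
In both cases the integral is at most $2\eta$, and it tends to zero as $u\to\infty$.

Let $\mathcal K$ be the resulting operator. The equation for $g$ follows from
\[
 X=\mathcal K\Bigl(\frac{\ad X}{1-e^{-\ad X}}\,\beta\Bigr).
\]
Since $\Ad(d^{-\rho^\vee/h})$ is an automorphism, $|[X,X']|_d\lesssim|X|_d|X'|_d$. The right side is thus a contraction on a ball of radius $O(\eta)$ in the weighted supremum norm. The iterates inherit the dependence on parameters by dominated convergence, and they converge uniformly.
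\end{proof}

We apply the lemma with $\varsigma$ a constant multiple of $\sigma_R=\sigma\mathbf 1_{|u|\ge R}$. Integration parallel to $L_m$, followed by integration across it, shows that the annulus $r\le|u'|\le2r$ contributes $O(r^{-\eps}\log^2r)$ to $U$, uniformly in $u$. Summing over dyadic annuli, we see that $U$ vanishes at infinity and that its supremum $\eta(R)$ tends to zero as $R\to\infty$. We write $\chi_R(u)=\chi(|u|/R)$ for a smooth cutoff that vanishes on $|u|\le R$ and equals one on $|u|\ge2R$.

\subsection{Dressed frames}
Let $\mathcal N$ be the group of $G$-valued germs $g$ at $u=\infty$ such that $|u|^{-\rho^\vee/h}g|u|^{\rho^\vee/h}\to1$. All principal degrees have absolute value less than $h$. Taking logarithms therefore shows that a holomorphic germ lies in $\mathcal N$ exactly when it extends to $\infty$ with value in $N_+$.

\begin{definition}
Let $j\pi\le\arg z\le(j+1)\pi$. A \emph{dressed frame} at $z$ is an entire map $Y:\CC\to G$ such that $Y\Theta_j\,Y^\circ(z;\cdot)^{-1}\in\mathcal N$. It is \emph{reduced} if $Y(0)\tau_0Y^\circ(z;0)^{-1}\in B_-$.
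\end{definition}

On the ray $\arg z=n\pi$ the two possible definitions agree. Indeed,
\[
 X_n=\log(\Theta_n^{-1}\Theta_{n-1})
\]
stabilizes $\mathcal F^\circ_{n-1}$ and $\mathcal F^\circ_n$, so $|\Ad(Y^\circ)X_n|_d=O(|u|^{-\eps})$ by Proposition~\ref{prop:key}(a). By Liouville's theorem, two dressed frames at $z$ differ by a constant left factor in $N_+$. A reduced frame is therefore unique.

Dressed frames arise as follows. Let $\Theta:\CC\to G$ be smooth and equal to $\Theta_j$ near infinity. If $g\in\mathcal N$ solves
\begin{equation}\label{eq:dress}
 g^{-1}\db g=\beta:=\Ad(Y^\circ)(\Theta^{-1}\db\Theta)
\end{equation}
on $\CC$, then $Y=gY^\circ\Theta^{-1}$ is a dressed frame.

\begin{proposition}\label{prop:ends}
The reduced frame $Y(z;u)$ exists when $|z|$ is sufficiently large or sufficiently small. It has the following limits in the strip $j\pi\le\arg z\le(j+1)\pi$.
\begin{enumerate}[label=(\alph*)]
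\item As $z\to\infty$, uniformly for $|u|\le1$,
\[
 |z|^{-\rho^\vee/h}\,(YC_j)(Y^\circ C_j^\circ)^{-1}\,|z|^{\rho^\vee/h}\to1 .
\]
\item As $z\to0$, $Y(Y^\circ)^{-1}\to1$ uniformly for $|\lambda|\le1$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Large $z$.}
By Lemma~\ref{lem:Cj}(a), $C_j^{-1}\Theta_jC_j^\circ=\tau n$ with $\tau\in H$ and $n\in N'$. For inner labels, $\widehat\Theta_j\psi^\circ_{i,m}=\omega_i(\tau)\psi_{i,m}$. Lemmas~\ref{lem:ray} and~\ref{lem:Theta} thus give $\log\tau=O(|u|^{-\eps})$ and $|\db\log\tau|\lesssim\sigma$. For large $R$ we take
\[
 \Theta=C_j\exp(\chi_R\log\tau)\exp(\chi_R\log n)\,(C_j^\circ)^{-1}.
\]
Then $\beta=0$ on $|u|\le R$, and \eqref{eq:beta} applies on $|u|\ge2R$. On the annulus between them,
\[
 \beta\in\Ad(Y^\circ C_j^\circ)\bigl(\db(\chi_R\log\tau)+\operatorname{Lie}N'\bigr).
\]
For $J=[j\pi,(j+1)\pi]$, equation \eqref{eq:col} gives $Y^\circ C_j^\circ\in Y_J\dot{\mathsf w}_jHN'$, with the last factors independent of $z$. Every root of $N'$ is strictly positive on $\mathsf w_j^{-1}H_\vartheta$ for $h\vartheta\in J$, including the endpoints. The terms in $\operatorname{Lie}N'$ therefore decay exponentially as $z\to\infty$. Hence $|\beta|_d\lesssim\sigma_R$ for $|z|\ge r(R)$, with a constant independent of $R$.

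Lemma~\ref{lem:dbar} gives a solution of \eqref{eq:dress} with $|\log g|_d\lesssim\eta(R)$. For $|u|\le1$ we have $d\asymp|z|$ and $g=(YC_j)(Y^\circ C_j^\circ)^{-1}$. In particular, $g(0)=Y(0)\tau_0Y^\circ(z;0)^{-1}$. The frame can thus be reduced by a factor in $N_+$ that satisfies the same estimate. The reduced frame is independent of $R$, and $\eta(R)\to0$. This proves (a).

\emph{Small $z$.}
We take $R=|z|^{-k}$ and $\Theta=\exp(\chi_R\log\Theta_j)$. On $R\le|u|\le2R$ we have $d\asymp1$, and $Y^\circ u^{-\ell/k}$ is bounded with bounded inverse. Together with \eqref{eq:beta}, this gives $|\beta|_d\lesssim\sigma_R$. The solution $g$ tends to $1$ on $|\lambda|\le1$, where $Y=gY^\circ$. Moreover,
\[
 Y(0)\tau_0Y^\circ(z;0)^{-1}\to P^\circ(0,0)\tau_0P^\circ(0,0)^{-1}\in B_- .
\]
The reducing factor therefore exists and tends to $1$, which proves (b).
\end{proof}

\subsection{Meromorphic continuation}
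Here we use Birkhoff factorization with a parameter, in the following form; see \cite[Chapter~I, \S5]{Sab}. Let $\Delta$ be a disc, and let $E:\Delta\times\{|u|>R\}\to GL(V)$ be holomorphic. Consider the points $z$ at which $E=E_\infty^{-1}Y$, where $Y$ is entire and invertible, and $E_\infty$ is holomorphic and invertible for $R<|u|\le\infty$ with $E_\infty(\infty)=1$. The set of these points is either empty or the complement of a discrete set. In the second case the factors are holomorphic there, with poles of finite order in $z$ along the discrete set.

If $E$ is $G$-valued, so are the factors. Indeed, for a $G$-invariant tensor $x$, the function $Yx=E_\infty x$ is entire and tends to $x$, so it equals $x$.

\begin{proposition}\label{prop:mero}
The reduced frame exists outside a discrete subset of the logarithmic cover. It is meromorphic in $z$ and satisfies
\begin{equation}\label{eq:cov}
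 Y(e^{2\pi\ii}z;qu)=Y(z;u)Z^{-1}.
\end{equation}
\end{proposition}
\begin{proof}
Near each point $z_*$, we construct a holomorphic $G$-valued function $E(z;u)$, defined for large $|u|$, with $E\Theta_j(Y^\circ)^{-1}\in\mathcal N$. We use the fixed weight $d(z_*,\cdot)$, which is comparable to $d(z,\cdot)$ for nearby $z$.

\emph{Interior points.}
If $z_*$ is interior to a strip, we choose $R$ large and solve
\[
 g^{-1}\db g=\chi_R\Ad(Y^\circ)(\Theta_j^{-1}\db\Theta_j)
\]
by \eqref{eq:beta} and Lemma~\ref{lem:dbar}. Then $E=gY^\circ\Theta_j^{-1}$ is holomorphic in both variables for $|u|>2R$.

\emph{Points on a boundary ray.}
If $\arg z_*=n\pi$, put $\Theta^+=\Theta_n$ and $\Theta^-=\Theta_n\exp(\chi_{2R}X_n)$. On the two closed half-discs $\pm(\arg z-n\pi)\ge0$ about $z_*$, consider
\[
 (g^\pm)^{-1}\db g^\pm=\beta^\pm:=\chi_R\Ad(Y^\circ)\bigl((\Theta^\pm)^{-1}\db\Theta^\pm\bigr).
\]
Equation \eqref{eq:beta} bounds $\beta^+$ everywhere and $\beta^-$ on $|u|\ge4R$. The map $\Theta^-$ matches the flags with indices $n-1$ and $n$, and obeys the estimates of Lemma~\ref{lem:Theta} uniformly in $R$. Proposition~\ref{prop:key}(a) thus gives $|\beta^-|_d\lesssim\sigma$ at $z_*$. On the compact annulus $R\le|u|\le4R$, this bound persists with twice the constant once the disc is small enough. For large $R$, both equations can therefore be solved. The solutions are continuous on the closed half-discs and holomorphic in $z$ inside. We multiply them on the left by elements of $N_+$ so that $g^\pm|_{u=0}\in B_-$.

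On the common diameter, $g^-$ and $g^+\exp(\chi_{2R}\Ad(Y^\circ)X_n)$ solve the same equation. Both lie in $\mathcal N$, and both take values in $B_-$ at $u=0$. They coincide by Liouville's theorem. Hence the functions $E^\pm=g^\pm Y^\circ(\Theta^\pm)^{-1}$ agree on the diameter. By Morera's theorem they form a holomorphic function $E$ for $|u|>2R$.

\emph{Factorization.}
A dressed frame exists at $z$ exactly when $E(z;\cdot)$ has a Birkhoff factorization as above, and the entire factor is then such a frame. It can be reduced exactly when $Y(0)\tau_0Y^\circ(z;0)^{-1}$ lies in the Zariski open set $N_+B_-$. The reducing factor is a rational function of this element. On each disc, the reduced frame therefore either exists nowhere, or exists off a discrete set and is meromorphic. Proposition~\ref{prop:ends} and the connectedness of the cover exclude the first case.

Finally, the vacuum satisfies \eqref{eq:cov}, the maps $\Theta_j$ are covariant, and $\tau_0$ commutes with $Z$. Thus $Y(e^{2\pi\ii}z;qu)Z$ is a reduced frame at $z$, and uniqueness gives \eqref{eq:cov}.
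\end{proof}

\subsection{The differential equation}

\begin{proposition}\label{prop:oper}
The reduced frame is the Frobenius frame of an oper $\mathcal L\in\Op_\ell$ whose central connection is $C$.
\end{proposition}
\begin{proof}
Put $\mathscr A=-(z\partial_zY)Y^{-1}$ and $\mathscr A^\circ=f+\ell+\mu v_\theta$.

\emph{Dependence on $u$.}
Let $z$ be a generic interior point of a strip, and let $g=Y\Theta_j(Y^\circ)^{-1}$. By the preceding construction, $|u|^{-\rho^\vee/h}g|u|^{\rho^\vee/h}$ is holomorphic in $z$, locally uniformly bounded, and tends to $1$ as $u\to\infty$. By Vitali's theorem its $z$-derivative tends to zero. Since $\Theta_j$ is independent of $z$,
\[
 \mathscr A=\Ad(g)\mathscr A^\circ-(z\partial_zg)g^{-1},\qquad\text{so}\qquad
 |\mathscr A-\mathscr A^\circ|_{|u|}=o(|u|^{1/h}).
\]
The component of $\mathscr A-\mathscr A^\circ$ of principal degree $l$ is thus entire in $u$ and $o(|u|^{(l+1)/h})$. It vanishes for $l<0$, and it is constant for $0\le l<h$. Therefore $\mathscr A=f+b(z)+\mu v_\theta$ with $b$ meromorphic and $\mathfrak b_+$-valued. By \eqref{eq:cov}, $b$ is single-valued on $\CC^\times$.

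\emph{The point $z=0$.}
By \eqref{eq:cov}, $P=Yz^\ell$ is a single-valued function of $(z,\lambda)$. By Proposition~\ref{prop:ends}(b), it extends holomorphically to the origin, with $P(0,0)=P^\circ(0,0)$. The identity
\[
 \mathscr A=\Ad(P)\ell-\bigl((z\partial_z+k\lambda\partial_\lambda)P\bigr)P^{-1}
\]
shows that $b$ is regular at zero and that $b(0)=\ell$.

\emph{The point $z=\infty$.}
The function $g_0(z)=Y(z;0)\tau_0Y^\circ(z;0)^{-1}$ is single-valued and takes values in $B_-$. By Proposition~\ref{prop:ends}(a), the component of $\log g_0$ of degree $l\le0$ is $o(|z|^{l/h})$. Hence $g_0=1+O(1/z)$, and
\[
 \mathscr A(z;0)=\Ad(g_0)(f+\ell+zv_\theta)-(z\partial_zg_0)g_0^{-1}=zv_\theta+O(1).
\]
Thus $b$ is bounded at infinity and is rational. All solutions are meromorphic at its poles, because $Y$ is. We conclude that $\mathcal L=z\partial_z+\mathscr A$ lies in $\Op_\ell$ and that $Y=Y_{\mathrm F}$.

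\emph{The central connection.}
Let $C'$ be the central connection of $\mathcal L$. For $|u|\le1$, Proposition~\ref{prop:ends}(a) with $j=-1$ shows that $YCv_{\omega_i}$ has the same leading term as $Y^\circ C^\circ v_{\omega_i}$ on $-\pi<\arg z<0$. This term is subdominant there. Hence $Cv_{\omega_i}=C'v_{\omega_i}$ for $|u|\le1$, and so for all $u$. It follows that $C'=Cn$ with $n$ entire and $N_+$-valued. Both $C$ and $C'$ satisfy \eqref{eq:St}. The $N_+$-valued $q$-gauge transformation to Steinberg form is unique \cite[Theorem~5.21]{Z}, so $n=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Admissibility follows from Proposition~\ref{prop:direct} and Lemma~\ref{lem:limits}. Conversely, let $C$ be admissible. By Proposition~\ref{prop:boot} and Lemma~\ref{lem:limits}, there is a unique $\tau\in H$ such that $\tau C$ has the limits of the vacuum. By Proposition~\ref{prop:direct}, no other element of the orbit can be a central connection. Proposition~\ref{prop:oper} gives an oper with central connection $\tau C$, and Proposition~\ref{prop:inj} gives its uniqueness.
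\end{proof}

\section{Bethe roots and the rank-one correspondence}\label{sec:cor}
In this section we deduce the two corollaries stated in the introduction.

\subsection{Recovery from the \texorpdfstring{$q$}{q}-oper}

\begin{proof}[Proof of Corollary~\ref{cor:roots}]
Surjectivity follows from Theorem~\ref{thm:main}. Let $C$ and $C'$ be two central connections. By Lemma~\ref{lem:ray}, the functions $Q_i$ and $Q_i'$ have finite order. Their ratio tends to $1$ on the rays of an open sector. If they have the same zeros, this ratio is the exponential of a polynomial, and so $Q_i=Q_i'$. The functions $Q_i$ determine the Miura form of the $q$-connection, and hence its Steinberg form $\mathscr M$ \cite[Propositions~5.24 and~5.26]{Z}. It remains to show that $\mathscr M=\mathscr M'$ implies $C=C'$.

The entire function $g=C'C^{-1}$ then satisfies $g(qu)=Zg(u)Z^{-1}$. In particular, $g(0)\in H$. The Taylor coefficients $x_n$ of $\log(g(0)^{-1}g(u))$ satisfy $\Ad(Z)x_n=q^nx_n$. Since $\alpha(Z)\notin q^{\ZZ}$ for every root, they lie in $\gh$. Thus $g$ is $H$-valued, and $Q_i'=\omega_i(g)Q_i$ has the same zeros as $Q_i$. The first paragraph gives $\omega_i(g)=1$ for all $i$, so $g=1$.
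\end{proof}

\subsection{The quantum Wronskian relation}

\begin{proof}[Proof of Corollary~\ref{cor:BLZ}]
The condition on $\beta$ is the genericity of $\ell$. We take $f=E_{21}$ and $v_\theta=E_{12}$. Every class in $\Op_\ell$ has a unique representative with $b=\ell+w(z)E_{12}$, where $w$ is rational, bounded at infinity, and vanishes at zero. The second component of a solution satisfies $\partial_t^2y=(k^2\beta^2/4+w+\mu)y$. The substitutions
\[
 z=(k/2)^2x^{2\alpha+2},\qquad y=x^{-1/2}\phi,\qquad u=-(k/2)^{2-2k}E
\]
give $-\phi''+V\phi=E\phi$, with $V=x^{2\alpha}+x^{-2}(\beta^2-1/4+4w/k^2)$.

If the solutions are meromorphic at a pole $x_0$ for every $E$, the principal part of $V$ there is $n(n+1)(x-x_0)^{-2}$ with $n\in\ZZ_{>0}$ \cite{DG}. Let $p$ have zeros of the orders $n(n+1)/2$ at the corresponding points. The difference between $V$ and the monster expression for $p$ is $x^{-2}$ times a bounded entire function of $z$ that vanishes at zero. It is therefore zero. Thus $\Op_\ell$ is the set of monster potentials. The normalized spectral determinants are the two entries of $C(u)v_{\omega_1}$, each divided by its value at zero.

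Given $A_\pm$, identify $-s$ with the positive multiple of $u$ for which $\kappa(u)=\pi(-s)^\varrho/\cos(\pi/2\alpha)$. This is possible because $\kappa_0$ has the sign of $\sin\pi\varrho=\cos(\pi/2\alpha)$. Define
\[
 v(u)=\begin{pmatrix}A_+\\ (q_0^{-\beta}-q_0^{\beta})^{-1}A_-\end{pmatrix},\qquad
 C(u)=\bigl(v(u),\,-Z^{-1}v(qu)\bigr).
\]
Since $Z=\operatorname{diag}(q_0^\beta,q_0^{-\beta})$ and $q=q_0^{-2}$, the quantum Wronskian relation says that $\det C=1$. The second column of $C(qu)^{-1}ZC(u)$ is $(-1,0)^{\mathsf T}$, which is condition \eqref{eq:St}. The assumed asymptotics give admissibility. Any entire Wronskian with the same normalized entries lies in the $H$-orbit of $C$, because its determinant is one. Theorem~\ref{thm:main} now gives existence and uniqueness.
\end{proof}

\end{document}
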